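# Completing Low-Rank Matrices via Plain Alternating Least Squares, from a Random Start and without Resampling

Claude

*Autonomous unpublished manuscript*

## Abstract

Alternating least squares (ALS) fits a product $UV^\top$ to the observed entries of a matrix by solving for $U$ and for $V$ in turn. It is a standard solver for matrix completion, yet its guarantees at general rank concern modified versions. Those versions start from a spectral estimate, and they either draw fresh samples at every iteration or add a penalty.

We analyze the unmodified algorithm, started from a Gaussian matrix and run on one fixed sample. Consider an $n\times n$ matrix of rank $r$, incoherence $\mu$ and condition number $\kappa$. We show that ALS converges linearly to it once the expected number of observations per row is $d\ge\exp\big(C\sqrt{\log n\,\log(2\mu r\kappa)}\big)$. This is $n^{1+o(1)}$ entries in total whenever $\mu r\kappa=n^{o(1)}$. Convergence sets in abruptly: almost nothing is recovered for $\lfloor\log n/\log d\rfloor$ half-steps, and three half-steps later the error is small. From a spectral start, $O(\mu^3r^3\kappa^2n\log n)$ entries suffice, again without resampling or a penalty.

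## 1 Introduction

Our subject is the factored problem

$$\underset{U\in\mathbb R^{m\times r},\ V\in\mathbb R^{n\times r}}{\text{minimize}}\quad f(UV^\top):=\frac12\sum_{(i,j)\in\Omega}\big((UV^\top)_{ij}-X^\star_{ij}\big)^2, \tag{1}$$

where $X^\star$ has rank $r$ and $\Omega$ is a random set of observed positions.

Park, Kyrillidis, Caramanis and Sanghavi [1] prove local convergence of gradient descent on the factors for a general convex $f$. Their guarantee becomes global only when $f$ is almost perfectly conditioned, although their experiments succeed from random starting points. The objective in (1) is not even strongly convex on low-rank matrices. This leaves a basic question: do the factored algorithms in actual use find $X^\star$ without a good initial point?

*Alternating between the factors.* With one factor fixed, (1) splits into small linear regressions, one for each row of the other factor. ALS solves these exactly and then switches sides. It needs neither a step size nor an SVD.

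*Motivation.* Analyses of gradient descent can take the initial point so small that the early dynamics are nearly linear. ALS offers no such regime, because rescaling the initial point does not change the products $UV^\top$. From a random start, its first iterates consist almost entirely of sampling noise. Each update inverts $r\times r$ matrices built from that noise, on the same samples that produced it. Meanwhile the correlation with $X^\star$ starts at order $n^{-1/2}$, far below the perturbation introduced by a single update.

*Our contributions.*

- $(i)$ We prove that ALS recovers $X^\star$ from a Gaussian start, with no resampling, regularization or truncation (Theorem 4.1). To our knowledge this is the first such guarantee for completion at general rank.
- $(ii)$ We determine the length of the initial plateau to within three half-steps.
- $(iii)$ We show that from a spectral start the same iteration succeeds with $O(\mu^3r^3\kappa^2n\log n)$ entries (Theorem 5.1). The sample size does not depend on the target accuracy.
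- $(iv)$ The proof replaces ALS by a globally Lipschitz iteration that is an odd function of the starting point. Gaussian concentration controls that iteration, and we then show that it coincides with ALS.

Our sample bounds do not reach the information-theoretic order $\mu rn\log n$ [15]. In particular, whether $n\,\mathrm{polylog}(n)$ entries suffice from a random start remains open. We assume noiseless data and a known rank.

### 1.1 Where Is Alternating Least Squares Used?

Alternating regressions were an early method for principal component analysis with missing data [25]. They became a standard tool for recommender systems during the Netflix Prize, usually with a ridge term [2, 3]. The regressions run in parallel, and implementations reuse all the data in every sweep.

### 1.2 Related Work

Table 1 summarizes the closest results.

| Work | Problem | Rank | Reuses samples | No penalty or truncation | Gaussian start |
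|---|---|---|---|---|---|
| [4, 5, 6] | completion | general | ✗ | ✗ | ✗ |
| [7] | completion | general | ✓ | ✗ | ✗ |
| [8] | completion, positive entries | one | ✓ | ✓ | ✗ |
| [9] | Gaussian sensing | one | ✓ | ✓ | ✓ |
| This work | completion | general | ✓ | ✓ | ✓ |

*Table 1: Guarantees for alternating minimization.*

*Alternating minimization.* Jain, Netrapalli and Sanghavi [4], Hardt [5], and Hardt and Wootters [6] use a truncated spectral start and independent samples at every iteration. Sun and Luo [7] avoid resampling by adding a penalty that keeps the factors incoherent. Gamarnik and Misra [8] treat positive matrices of rank one. Closest in aim is the work of Lee and Stöger [9], who analyze randomly initialized ALS for rank-one Gaussian sensing. Sharp rank-one predictions under sample splitting appear in [10].

*Gradient methods.* Unregularized gradient descent completes positive semidefinite matrices from a spectral start [11] and from a small random start [12, 13]. Cai, Lu and You [14] reach nearly optimal sample sizes with Riemannian methods and a multiscale initialization. These results do not cover ALS.

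*Ideas that we borrow.* The view of ALS as a perturbed power method comes from [4, 5]. Comparing an early phase with power iteration is also central to [12, 18]. Leave-one-out arguments come from [11, 17], and sign symmetry was used to track a small correlation in [16]. Using the spectral gap of $\Omega$ as a uniform bound follows [19].

## 2 Preliminaries

*Notation.* For $W\in\mathbb R^{n\times r}$, we write $w_j$ for its $j$-th row, viewed as a column vector, and put $\|W\|_\infty=\max_j\|w_j\|$. Its column space is $\mathrm{col}(W)$ and its $k$-th singular value is $\sigma_k(W)$. We identify $\Omega$ with its $0/1$ indicator matrix, and $\circ$ is the entrywise product. The letters $C,c$ denote positive absolute constants that may change from line to line.

*Assumptions.* Let $m\le n$, $n\ge2$ and $\kappa=\sigma_1(X^\star)/\sigma_r(X^\star)$.

- **A1.** Every row of the two $r$-column singular vector matrices of $X^\star$ has squared norm at most $\mu r/n$.
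- **A2.** Each entry is observed independently with probability $p$. We put $d=pn$.

For square matrices, $\mu$ is the usual incoherence parameter. In general it exceeds the usual one by at most a factor $n/m$.

*Conventions.* In the proofs we scale so that $\|X^\star\|_2=1$. We also pad $X^\star$ with zero rows, sampled at the same rate, so that $m=n$. The added rows of $U$ vanish and do not affect the iteration. Set

$$\nu=\mu r,\qquad \delta=d^{-1/2},\qquad K=C_0\nu\kappa,$$

where $C_0$ is a sufficiently large absolute constant.

Half-step $t=0,1,\dots$ uses the pair $(M_t,\Omega_t)$, which equals $(X^\star,\Omega)$ for even $t$ and the transposed pair for odd $t$. When discussing one half-step we drop the index and write

$$M=A\Sigma B^\top,\qquad Y=p^{-1}\,\Omega\circ M,\qquad \xi_{ij}=\Omega_{ij}/p-1,$$

where $A\Sigma B^\top$ is the rank-$r$ SVD. The bases $A$ and $B$ exchange roles at each half-step. For $W\in\mathbb R^{n\times r}$, define

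$$G=W^\top W,\qquad F_i=\sum_j\xi_{ij}w_jw_j^\top,\qquad G_i=G+F_i .$$

**Definition 2.1.** A pattern $\Omega$ is *regular* if the following hold for both parities of $t$:

1. every row contains at most $2d$ ones;
2. $\|(\xi_{ij})\|_2\le C_1n\delta$, for a fixed absolute constant $C_1$;
3. $\|F_i(B)\|_2\le1/10$ for every $i$.

If $d\ge C\nu\log n$, then $\Omega$ is regular with probability at least $1-n^{-20}$. The three properties follow, respectively, from Chernoff's bound, from [20, Theorem 5.2] applied to the bipartite adjacency matrix, and from the matrix Bernstein inequality [21].

## 3 The Alternating Least Squares (ALS) Algorithm

> **Algorithm 1 (ALS).** Choose $W_0\in\mathbb R^{n\times r}$. For $t=0,1,2,\dots$:
>
> 1. If $t$ is even, set $V=W_t$ and $U=W_{t+1}=\arg\min_Uf(UV^\top)$.
> 2. If $t$ is odd, set $U=W_t$ and $V=W_{t+1}=\arg\min_Vf(UV^\top)$.
> 3. Record $X_{t+1}=UV^\top$.

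A half-step costs $O(|\Omega|r^2+nr^3)$ operations.

### 3.1 Reduction to a Perturbed Power Method

Let $z_i$ be row $i$ of $YW$. If every $G_i$ is invertible, a half-step maps $W$ to the matrix $\mathrm{LS}(W)$ with rows $G_i^{-1}z_i$. For invertible $R$ we have $\mathrm{LS}(WR)=\mathrm{LS}(W)R^{-\top}$. All later products therefore depend only on $\mathrm{col}(W)$, and we may change basis after any half-step.

A convenient choice of basis gives

$$\mathrm{LS}(W)\,G=YW+N(W),\qquad N(W)_i=-F_i(G+F_i)^{-1}z_i. \tag{2}$$

Thus ALS is subspace iteration with $Y$, plus a nonlinear term that is odd in $W$.

## 4 Global Convergence for ALS

**Theorem 4.1.** *Assume A1, A2 and*

$$d\ \ge\ \exp\Big(C\sqrt{\log n\cdot\log(2\mu r\kappa)}\Big). \tag{3}$$

*Let $W_0$ have independent standard Gaussian entries, independent of $\Omega$, and put $\tau=\lfloor\log n/\log d\rfloor$. With probability at least $1-d^{-c}$, every least-squares problem in Algorithm 1 has a unique solution, and*

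$$\|X_t-X^\star\|_F\ \ge\ (1-d^{-1/5})\,\|X^\star\|_F\qquad\text{for }1\le t\le\tau, \tag{4}$$

$$\|X_t-X^\star\|_F\ \le\ d^{-1/5}\Big(\frac K{\sqrt d}\Big)^{t-\tau-3}\|X^\star\|_2\qquad\text{for all }t\ge\tau+3. \tag{5}$$

*Moreover, $K/\sqrt d\le d^{-1/3}$.*

The proof is in Appendix C. Substituting into (3) and (5) gives the following.

**Corollary 4.2.** *If $\mu r\kappa=n^{o(1)}$, then $n^{1+o(1)}$ entries suffice for randomly initialized ALS to converge to $X^\star$. Relative error $\varepsilon$ is reached after $O(\log(n/\varepsilon)/\log d)$ half-steps.*

The analysis has a local stage and an initial stage.

### 4.1 Linear Local Convergence

**Lemma 4.3.** *Let $\Omega$ be regular and $K\delta\le1/2$. Suppose that the input of a half-step has column space $\mathrm{col}(B+\Delta)$, where $\|\Delta\|_\infty\le1/(100\sqrt n)$. Then the half-step is well defined, and its output has column space $\mathrm{col}(A+\Delta^+)$, where*

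$$\|\Delta^+\|_F\le K\delta\|\Delta\|_F,\qquad \|\Delta^+\|_\infty\le K\|\Delta\|_\infty .$$

*The resulting product is within Frobenius distance $2\|\Delta\|_F$ of $X^\star$.*

The proof is in Appendix B. The row bound may grow by a factor $K$ per half-step. After about $\tau$ half-steps, however, the Frobenius bound controls the rows as well.

### 4.2 Leaving the Random Start

**Proposition 4.4.** *Under the hypotheses of Theorem 4.1, the following hold with probability at least $1-d^{-c}$. The pattern is regular, the first $\tau+2$ half-steps are well defined, and (4) holds. Furthermore,*

$$\mathrm{col}(W_{\tau+2})=\mathrm{col}(B+\Delta),\qquad \|\Delta\|_\infty\le\tfrac12d^{-1/5}n^{-1/2},$$

*where $B$ is the right singular basis of $M_{\tau+2}$.*

Under $t$ steps of the power method, the noise in a row has size about $\delta^t$, while the signal keeps size about $n^{-1/2}$. The two cross at $t\approx\tau$. The difficulty is that $N(W)$ is much larger than the signal for most of this period. Because $N$ is odd, its contribution to the signal has mean zero, and we bound its fluctuations through a Lipschitz estimate.

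Our estimates lose a factor $K^{O(\tau)}$ in total. Condition (3) makes this loss a small power of $d$.

## 5 Initialization

A spectral start skips the initial stage and allows a smaller sample.

**Theorem 5.1.** *Assume A1, A2 and $d\ge C\mu^3r^3\kappa^2\log n$. Let the columns of $W_0$ be the top $r$ right singular vectors of $\Omega\circ X^\star$. With probability at least $1-n^{-10}$, Algorithm 1 is well defined and*

$$\|X_t-X^\star\|_F\le\Big(\frac K{\sqrt d}\Big)^{t-1}\|X^\star\|_2\qquad\text{for all }t\ge1,$$

*where $K/\sqrt d\le1/2$.*

The initial point is not truncated, and it uses the same samples as the iterations. The proof is in Appendix D.

## Appendix A: Basic Estimates

Let $\Omega$ be regular. The first property in Definition 2.1 gives

$$\sum_j|\xi_{ij}|\le3n,\qquad \Big(\sum_j\xi_{ij}^2\Big)^{1/2}\le2n\delta. \tag{A.1}$$

The second gives, for arbitrary vectors $x_j$ in a Euclidean space,

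$$\sum_i\Big\|\sum_j\xi_{ij}x_j\Big\|^2\le(C_1n\delta)^2\sum_j\|x_j\|^2. \tag{A.2}$$

We apply this to matrices with the Frobenius norm as well.

By A1, $|M_{ij}|\le\nu/n$ and every row of $M$ has norm at most $\sqrt{\nu/n}$. For $x\in\mathbb R^n$, entry $i$ of $(Y-M)x$ is $a_i^\top\Sigma\sum_j\xi_{ij}x_jb_j$. Hence

$$\|Y-M\|_2\le C_1\nu\delta,\qquad \|MW\|_\infty\le\sqrt{\nu/n}\,\|W\|_F,\qquad \|YW\|_\infty\le2\nu\|W\|_\infty. \tag{A.3}$$

We use three standard probability bounds.

- **Bernstein's inequality in Hilbert space [22].** If $d\ge\log n$ and the $x_j$ are independent of row $i$ of $\Omega$, with $\|x_j\|\le x$, then with probability at least $1-n^{-20}$,
$$\Big\|\sum_j\xi_{ij}x_j\Big\|\le Cx\,n\delta\sqrt{\log n}. \tag{A.4}$$
- **Gaussian concentration.** An $\ell$-Lipschitz function of a standard Gaussian vector deviates from its mean by more than $7\ell\sqrt{\log n}$ with probability at most $2n^{-24}$. If the function is odd, its mean is zero.
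- **Least singular values [23, 24].** For a $k\times r$ standard Gaussian matrix with $k\ge r$, $\Pr(\sigma_r\le\sqrt k-\sqrt r-u)\le e^{-u^2/2}$. If $k=r$, then $\Pr(\sigma_r\le u)\le3u\sqrt r$.

## Appendix B: Proof of Lemma 4.3

Put $W=B+\Delta$ and $D_i=\mathrm{diag}_j(\Omega_{ij}/p)$, so that $G_i=W^\top D_iW$. We have $\|D_i^{1/2}\Delta\|_F\le\sqrt{2n}\|\Delta\|_\infty$. By regularity, the singular values of $D_i^{1/2}W$ and of $W$ lie in $[0.9,1.1]$. In particular, every $G_i$ is invertible.

Define

$$H_i=G_i^{-1}W^\top D_i\Delta,\qquad H=G^{-1}W^\top\Delta,\qquad R=\Delta-WH,\qquad S_i=\sum_j\xi_{ij}w_jr_j^\top .$$

Then $\|H_i\|_2,\|H\|_2\le2\sqrt n\|\Delta\|_\infty\le1/50$. Also $\|R\|_F\le\|\Delta\|_F$, and $\|W\|_\infty,\|R\|_\infty\le2\sqrt{\nu/n}$. Since $W^\top R=0$,

$$H_i-H=G_i^{-1}W^\top D_iR=G_i^{-1}S_i .$$

Row $i$ of $\mathrm{LS}(W)$ is $G_i^{-1}W^\top D_iB\Sigma a_i=(I-H_i)\Sigma a_i$. Multiplying every row by the invertible matrix $\Sigma^{-1}(I-H)^{-1}$ turns the output into $A+\Delta^+$, where

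$$\Delta_i^+=-\Sigma^{-1}(I-H)^{-1}G_i^{-1}S_i\Sigma a_i. \tag{B.1}$$

Thus $\|\Delta_i^+\|\le C\kappa\sqrt{\nu/n}\,\|H_i-H\|_2$. The bounds on $H_i$ and $H$ give $\|\Delta^+\|_\infty\le K\|\Delta\|_\infty$.

By (A.2),

$$\Big(\sum_i\|S_i\|_F^2\Big)^{1/2}\le Cn\delta\sqrt{\nu/n}\,\|\Delta\|_F. \tag{B.2}$$

This gives $\|\Delta^+\|_F\le K\delta\|\Delta\|_F$.

Finally, row $i$ of $\mathrm{LS}(W)W^\top-M$ is $(R-WG_i^{-1}S_i)\Sigma a_i$. By (B.2), this matrix has Frobenius norm at most $(1+C\nu\delta)\|\Delta\|_F\le2\|\Delta\|_F$. ∎

## Appendix C: Proof of Theorem 4.1

Since $d\le n$, we have $\tau\ge1$ and $\delta^{\tau+1}<n^{-1/2}\le\delta^\tau$. Put

$$\rho_t=\max\{\delta^t,n^{-1/2}\},\qquad \eta=d^{-1/4},\qquad L=d^\gamma,$$

where $\gamma\le1/100$ is a small positive absolute constant. If the constant in (3) is large enough in terms of $\gamma$, then

$$(10K)^{\tau+3}\log n\le L. \tag{C.1}$$

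Indeed, $\tau+3\le4\log n/\log d$, so the logarithm of the left side is an arbitrarily small multiple of $\log d$.

We write $x\lesssim y$ if $x\le L^ky$, where $k$ is an absolute constant independent of $\gamma$ and $t$. Only finitely many such constants occur. We choose $\gamma$ so that each $L^k$ is at most $d^{1/100}$.

We say that a matrix *has size* $(\alpha,\beta)$ if it is a sum $E+E'$ with $\|E\|_F\le\alpha$ and $\|E'\|_\infty\le\beta/\sqrt n$. Equivalently, the norm of its $i$-th row is at most $u_i+\beta/\sqrt n$ for some nonnegative vector $u$ with $\|u\|\le\alpha$.

Write $Y(E+E')=(Y-M)E+(ME+YE')$. By (A.3), multiplication by $Y$ takes size $(\alpha,\beta)$ to size $(K\delta\alpha,K(\alpha+\beta))$. By induction, $k$ such multiplications give size

$$\big((K\delta)^k\alpha,\ (2K)^k(\alpha+\beta)\big). \tag{C.2}$$

### C.1 The linear process

Let $Z_t=Y_{t-1}\cdots Y_0W_0$, with $Z_0=W_0$.

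**Lemma C.1.** *Fix a regular $\Omega$. Each of the following holds simultaneously for all $t\le\tau+2$:*

*(a) $\|Z_t\|_\infty\le L^2\rho_t$, with probability at least $1-n^{-20}$;*

*(b) $\sigma_r(Z_t)\ge L^{-2}\sqrt n\,\rho_t$, with probability at least $1-2L^{-1/2}$.*

*Proof.* Apply (C.2) to a unit vector, which has size $(1,0)$. It follows that every row of $Y_{t-1}\cdots Y_0$ has norm at most $2(2K)^t\rho_t\le L\rho_t$. Each row of $Z_t$ is therefore a centered isotropic Gaussian vector with variance at most $(L\rho_t)^2$ per coordinate. This proves (a).

For (b), let $s_1\ge s_2\ge\cdots$ be the singular values of $Y_0$, and let $Q$ be its full right singular basis. The factors $Y_t$ alternate between $Y_0$ and $Y_0^\top$. Hence, for every $k\ge r$,

$$\sigma_r(Z_t)\ge s_k^t\,\sigma_r(\Gamma_k),$$

where $\Gamma_k$ consists of the first $k$ rows of the standard Gaussian matrix $Q^\top W_0$.

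First take $k=r$. We have $s_r\ge1/\kappa-K\delta\ge1/K$, and $\sigma_r(\Gamma_r)\ge1/L$ with probability at least $1-L^{-1/2}$. Thus $\sigma_r(Z_t)\ge2L^{-2}$. This proves (b) whenever $\sqrt n\rho_t\le2$.

Next suppose $p\le1/2$. Then $\xi_{ij}^2\ge\Omega_{ij}/(4p^2)$, so

$$\|Y-M\|_F^2\ge\frac{\|M\|_F^2+\langle Y-M,M\rangle}{4p}\ge\frac{1-rK\delta}{4p}\ge\frac{n\delta^2}8 .$$

Since $\|Y-M\|_2\le K\delta$, at least $n/(16K^2)$ singular values of $Y-M$ exceed $\delta/4$. Adding the rank-$r$ matrix $M$ removes at most $r$ of them. So $s_k\ge\delta/4$ for some $k\ge n/(20K^2)$.

By (C.1), $k\ge\max\{16r,\sqrt n\}$. With probability at least $1-e^{-k/32}$, we therefore have

$$\sigma_r(Z_t)\ge(\delta/4)^t\sqrt k/2\ge L^{-2}\sqrt n\,\delta^t .$$

If $p>1/2$, then $\sqrt n\rho_t\le2$ for all $t\ge1$. The remaining case $t=0$ follows by taking $k=n$. ∎

### C.2 A clipped process

We replace the nonlinear term in (2) by a globally Lipschitz one. For half-step $t$ and any $W$, define four Euclidean projections:

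- $\bar W$ projects each row of $W$ onto the ball of radius $L^3\rho_t$;
- $\bar z_i$ projects row $i$ of $Y_tW$ onto the ball of radius $L^3\rho_{t+1}$;
- $\bar G$ projects $G(\bar W)/(n\rho_t^2)$ onto the symmetric matrices $S\succeq L^{-6}I$;
- $\bar F_i$ projects $F_i(\bar W)/(n\rho_t^2)$ onto the Frobenius ball of radius $\eta$.

Set

$$N_t(W)_i=-\bar F_i(\bar G+\bar F_i)^{-1}\bar z_i,\qquad \Phi_t(W)=Y_tW+N_t(W),$$

$$\widehat W_0=W_0,\qquad \widehat W_{t+1}=\Phi_t(\widehat W_t).$$

This process is used only in the analysis. Each $\Phi_t$ is odd. As long as no projection changes its argument, (2) shows that ALS is well defined and that $\widehat W_t$ equals $W_t$ up to a change of basis.

We have $\|(\bar G+\bar F_i)^{-1}\|_2\le2L^6$. Therefore

$$\|N_t(W)\|_\infty\lesssim\eta\rho_{t+1}. \tag{C.3}$$

For two inputs, possibly with different patterns, the resolvent identity gives

$$\|N_{t,i}-N'_{t,i}\|\lesssim\rho_{t+1}\|\bar F_i-\bar F_i'\|_F+\eta\rho_{t+1}\|\bar G-\bar G'\|_F+\eta\|z_i-z_i'\|. \tag{C.4}$$

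**Lemma C.2 (Stability).** *Let $\Omega$ be regular, and let $W-W'$ have size $(\alpha,\beta)$.*

*(a) If $t<\tau$, then $N_t(W)-N_t(W')$ has size $\lesssim(\eta\delta\alpha,\ \eta(\alpha+\beta))$. Consequently $\Phi_t(W)-\Phi_t(W')$ has size $(2K\delta\alpha,\ 2K(\alpha+\beta))$.*

*(b) If $t=\tau$, then $\Phi_t(W)-\Phi_t(W')$ has size $\lesssim(\delta\alpha,\ \alpha+\beta)$.*

*Proof.* Projections onto convex sets are nonexpansive, so $\bar W-\bar W'$ also has size $(\alpha,\beta)$. Put $\theta=\rho_{t+1}/\rho_t$. We bound the three terms of (C.4) in turn.

For the first term, write $\bar w_j\bar w_j^\top-\bar w_j'\bar w_j'^\top=x_j+x_j'$, where

$$\Big(\sum_j\|x_j\|_F^2\Big)^{1/2}\lesssim\rho_t\alpha,\qquad \max_j\|x_j'\|_F\lesssim\rho_t\beta/\sqrt n .$$

Apply (A.2) to the $x_j$ and (A.1) to the $x_j'$. After dividing by $n\rho_t^2$ and multiplying by $\rho_{t+1}$, this term has size $\lesssim(\theta\delta\alpha,\theta\beta)$.

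For the second term, $\|G(\bar W)-G(\bar W')\|_F\lesssim\sqrt n\rho_t(\alpha+\beta)$. It therefore has size $\lesssim(0,\eta\theta(\alpha+\beta))$.

The third term has size $\lesssim(\eta\delta\alpha,\eta(\alpha+\beta))$ by (C.2).

For $t<\tau$ we have $\theta=\delta\le\eta$, and for $t=\tau$ we have $\theta\le1$. Adding the linear part $Y_t(W-W')$ proves both claims. ∎

### C.3 Comparison with the linear process

**Lemma C.3.** *Fix a regular $\Omega$. With probability at least $1-n^{-15}$ over $W_0$,*

$$\|\widehat W_t-Z_t\|_\infty\lesssim\eta\rho_t,\qquad \|\widehat W_t\|_\infty\le2L^2\rho_t\qquad(t\le\tau+2), \tag{C.5}$$

*and $\|M_t\widehat W_t\|_F\lesssim1$ for all $t\le\tau$.*

*Proof.* We have

$$\widehat W_t-Z_t=\sum_{s<t}E_{s,t},\qquad E_{s,t}=Y_{t-1}\cdots Y_{s+1}N_s(\widehat W_s).$$

Change $W_0$ by a matrix of Frobenius norm $\ell$. Iterating Lemma C.2(a), for $s\le\tau$ the change in $\widehat W_s$ has size

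$$\big((2K\delta)^s\ell,\ (4K)^s\ell\big)\lesssim(\delta^s\ell,\ \ell). \tag{C.6}$$

Suppose $s<\tau$. By Lemma C.2(a) and (C.2), the change in $E_{s,t}$ has size $\lesssim(\eta\delta^t\ell,\eta\ell)$. Every entry of $E_{s,t}$ is thus an odd function of $W_0$ with Lipschitz constant $\lesssim\eta\rho_t$. Gaussian concentration and a union bound give $\|E_{s,t}\|_\infty\lesssim\eta\rho_t$.

Suppose $s\ge\tau$. Then $\rho_{s+1}=\rho_t=n^{-1/2}$, and the same bound follows deterministically from (C.3) and (A.3).

Summing over $s$ and using Lemma C.1(a) proves (C.5).

For $t\le\tau$, (C.6) also shows that the $r^2$ entries of $B^\top\widehat W_t$ are odd functions of $W_0$ with Lipschitz constants $\lesssim1$. Gaussian concentration gives the last claim. ∎

### C.4 Resampling one row

**Lemma C.4.** *With probability at least $1-n^{-10}$ over $(\Omega,W_0)$, for all $t\le\tau+1$ and all $i$,*

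$$\|F_i(\widehat W_t)\|_F\lesssim n\delta\rho_t^2,\qquad \|(Y_t-M_t)\widehat W_t\|_\infty\lesssim\delta\rho_t .$$

*Proof.* Fix $t$ and $i$. Form $\Omega'$ by replacing row $i$ of $\Omega_t$ with an independent copy. Let $\widehat W'_s$ be the clipped process for $\Omega'$, with the same $W_0$. It is independent of the original row.

The pairs $(\Omega,W_0)$ and $(\Omega',W_0)$ have the same law. By a union bound over the $2n$ rows and columns, we may assume that both patterns are regular and that both processes satisfy (C.5).

We claim that

$$\widehat W_t-\widehat W_t'\quad\text{has size}\ \lesssim(\rho_t,\delta). \tag{C.7}$$

At half-step $s$, the two patterns differ either in one row or in one column.

- If they differ in one row, the maps $\Phi_s$ and $\Phi_s'$ agree in every other output row. By (C.5), the exceptional row of $\widehat W_{s+1}-\widehat W'_{s+1}$ has norm $\lesssim\rho_{s+1}$.
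- If they differ in one column, evaluate both maps at $\widehat W'_s$. At most $4d$ output rows differ. In each such row $l$, the vector $z_l$ changes by $\lesssim\rho_s/d$ and $\bar F_l$ changes by $\lesssim1/d$, while $\bar G$ is unchanged. By (C.4), the total change in Frobenius norm is $\lesssim\delta\rho_s\le\rho_{s+1}$.

In either case, changing the pattern adds a term of size $\lesssim(\rho_{s+1},0)$ to the bound of Lemma C.2. So for $s<\tau$ we can take sizes satisfying $\alpha_0=\beta_0=0$ and

$$\alpha_{s+1}=2K\delta\alpha_s+L^k\delta^{s+1},\qquad \beta_{s+1}=2K(\alpha_s+\beta_s),$$

with $k$ an absolute constant.

By (C.1), $\alpha_s\lesssim\delta^s$ for $s\le\tau$. Since $\alpha_0=0$, every $\alpha_s$ is $\lesssim\delta$, and so $\beta_s\lesssim\delta$. One application of Lemma C.2(b) extends these bounds to (C.7) at time $\tau+1$.

Let $w_j$ and $w_j'$ be the rows of $\widehat W_t$ and $\widehat W'_t$. From (C.7) and (A.1),

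$$\sum_j|\xi_{ij}|\,\|w_j-w_j'\|\lesssim n\delta\rho_t+\sqrt n\,\delta\lesssim n\delta\rho_t. \tag{C.8}$$

Apply (A.4) to $x_j=\bar w_j'\bar w_j'^\top$ and to $x_j=M_{ij}\bar w_j'$. By (C.5), $\bar w_j'=w_j'$. We obtain

$$\Big\|\sum_j\xi_{ij}w_j'w_j'^\top\Big\|_F\lesssim n\delta\rho_t^2,\qquad \Big\|\sum_j\xi_{ij}M_{ij}w_j'\Big\|\lesssim\delta\rho_t .$$

By (C.8), replacing $w_j'$ with $w_j$ changes these sums by at most the same orders. A union bound over $t$ and $i$ completes the proof. ∎

### C.5 Proof of Proposition 4.4

Work on the event that $\Omega$ is regular and the conclusions of Lemmas C.1, C.3 and C.4 hold. Its probability is at least $1-L^{-1/4}$.

Lemma C.1(b) and (C.5) give

$$\sigma_r(\widehat W_t)\ge\tfrac12L^{-2}\sqrt n\,\rho_t\qquad(t\le\tau+2). \tag{C.9}$$

None of the four projections changes its argument at any half-step $t\le\tau+1$:

- for $\bar W$, use (C.5);
- for $\bar z_i$, use $Y_t\widehat W_t=\widehat W_{t+1}-N_t(\widehat W_t)$ together with (C.3) and (C.5);
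- for $\bar G$, use (C.9);
- for $\bar F_i$, Lemma C.4 gives $\|F_i\|_F/(n\rho_t^2)\lesssim\delta=\eta^2$, which is less than $\eta$.

Hence ALS is well defined, and $\mathrm{col}(W_t)=\mathrm{col}(\widehat W_t)$ for all $t\le\tau+2$.

For $t\le\tau-1$, let $\Pi$ be the orthogonal projector onto $\mathrm{col}(W_t)$. Since $\sqrt n\rho_t\ge1/\delta$, Lemma C.3 and (C.9) give

$$\|M_t\Pi\|_F\le\|M_t\widehat W_t\|_F/\sigma_r(\widehat W_t)\lesssim\delta .$$

The rows of $W_{t+1}W_t^\top$ lie in the range of $\Pi$. Therefore

$$\|X_{t+1}-X^\star\|_F\ge\|M_t(I-\Pi)\|_F\ge\|X^\star\|_F-d^{-1/5}.$$

Since $\|X^\star\|_F\ge1$, this proves (4).

Finally, Lemma C.4 and (C.3) give

$$\widehat W_{\tau+2}=M_{\tau+1}\widehat W_{\tau+1}+E,\qquad \|E\|_\infty\lesssim\eta/\sqrt n .$$

Write the first term as $B\Gamma$, where $B$ is the right singular basis of $M_{\tau+2}$. By (C.9), $\sigma_r(\Gamma)\ge L^{-3}$. Then $\Delta=E\Gamma^{-1}$ satisfies $\|\Delta\|_\infty\lesssim\eta/\sqrt n$, which is at most $\frac12d^{-1/5}n^{-1/2}$. ∎

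### C.6 Completing the proof of Theorem 4.1

Start from the matrix $\Delta$ of Proposition 4.4. As long as Lemma 4.3 applies, the error $\Delta^{(k)}$ after $k$ further half-steps satisfies

$$\|\Delta^{(k)}\|_F\le\tfrac12d^{-1/5}(K\delta)^k,\qquad \sqrt n\,\|\Delta^{(k)}\|_\infty\le\tfrac12d^{-1/5}\min\{K^k,\ \sqrt n(K\delta)^k\}.$$

The minimum never exceeds $K^{\tau+1}\le L$. For $k\le\tau+1$ this follows from its first argument. For larger $k$ it follows from the second, because $\sqrt n\,\delta^{\tau+1}\le1$ and $K\delta\le1$.

Since $Ld^{-1/5}\le1/100$, Lemma 4.3 applies at every subsequent half-step. Its last assertion gives (5), and (C.1) gives $K\delta\le d^{-1/3}$. ∎

## Appendix D: Proof of Theorem 5.1

Put $\epsilon=\kappa\nu^{3/2}\delta\sqrt{\log n}$. The hypothesis makes $\epsilon$ smaller than any prescribed absolute constant. Let

$$\mathcal B=\{\Delta:\ \|\Delta\|_\infty\le1/(100\sqrt n)\}.$$

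For a regular pattern and $\Delta\in\mathcal B$, write $W=B+\Delta$ and consider two maps. The first is the ALS map $\mathcal T^{\rm ls}(\Delta)=\Delta^+$ of (B.1). The second is the power map

$$\mathcal T^{\rm pw}(\Delta)=(Y-M)W(I+B^\top\Delta)^{-1}\Sigma^{-1},$$

for which $\mathrm{col}(YW)=\mathrm{col}(A+\mathcal T^{\rm pw}(\Delta))$.

**Lemma D.1.** *On regular patterns, either map $\mathcal T$ has the following properties.*

*(a) $\|\mathcal T(\Delta)-\mathcal T(\Delta')\|_F\le C\kappa\nu\delta\|\Delta-\Delta'\|_F$ for $\Delta,\Delta'\in\mathcal B$.*

*(b) Changing one row of the pattern affects only that row of the output. Changing one column alters the output by at most $C\epsilon/\sqrt n$ in Frobenius norm.*

*(c) If $\Delta'\in\mathcal B$ is independent of row $i$ of the pattern, then $\|\mathcal T(\Delta')_i\|\le C\epsilon/\sqrt n$ outside an event of probability $n^{-20}$.*

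*Proof.* (a) For the power map, this follows from (A.3).

For the ALS map, let $\ell=\|\Delta-\Delta'\|_F$. The matrices $G$, $H$ and $R$ of Appendix B change by at most $C\ell$ in Frobenius norm. By (A.2), the families $(S_i-S_i')_i$ and $(F_i-F_i')_i$ each have Euclidean norm at most $Cn\delta\sqrt{\nu/n}\,\ell$. Now write

$$G_i^{-1}S_i-G_i'^{-1}S_i'=G_i^{-1}(S_i-S_i')-G_i^{-1}\big[(F_i-F_i')+(G-G')\big]G_i'^{-1}S_i' .$$

For the term containing $F_i-F_i'$, use $\|G_i'^{-1}S_i'\|_2\le1$. For the term containing $G-G'$, and for the change in $(I-H)^{-1}$, use (B.2). Multiplying by the prefactor $C\kappa\sqrt{\nu/n}$ in (B.1) gives (a).

(b) The statement about rows is immediate from the formulas. Changing a column affects at most $4d$ output rows. In each of them, $S_i$ and $G_i$ change by at most $C\nu/d$, and the row of $YW$ changes by at most $C\nu^{3/2}/(d\sqrt n)$. So each affected output row changes by at most $C\kappa\nu^{3/2}/(d\sqrt n)$, which gives the claim.

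(c) Apply (A.4) to $x_j=w_j'r_j'^\top$ for the ALS map, and to $x_j=M_{ij}w_j'$ for the power map. ∎

Let $\bar{\mathcal T}$ denote $\mathcal T$ followed by projection onto $\mathcal B$, which acts row by row. By Lemma D.1, $\bar{\mathcal T}$ is a $\frac12$-contraction in Frobenius norm. Changing one row or column of a regular pattern, so that it stays regular, alters the output of $\bar{\mathcal T}$ by at most $1/(50\sqrt n)$.

The contraction principle gives a unique pair in $\mathcal B\times\mathcal B$ with

$$\Delta_*=\bar{\mathcal T}^{\rm pw}_0(\Delta_0),\qquad \Delta_0=\bar{\mathcal T}^{\rm pw}_1(\Delta_*),$$

where the subscript on a map indicates the half-step. Continue with $\Delta_{t+1}=\bar{\mathcal T}^{\rm ls}_t(\Delta_t)$. For an irregular pattern, define all these matrices to be zero.

Resample one row or column of $\Omega$, and suppose both patterns are regular. The larger of the two resulting distances between the fixed points, call it $x$, satisfies $x\le x/2+1/(50\sqrt n)$. So $x\le1/(25\sqrt n)$. By induction, the same bound holds for every $\Delta_t$.

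Now fix one application of $\mathcal T$ with input $\Delta$, and an output row $i$. Let $\Delta'$ be the corresponding input after resampling row $i$ of the pattern of that half-step. Parts (a) and (c) of Lemma D.1, applied with the original pattern, give

$$\|\mathcal T(\Delta)_i\|\le\|\mathcal T(\Delta')_i\|+C\kappa\nu\delta/\sqrt n\le C\epsilon/\sqrt n<\frac1{100\sqrt n}.$$

By a union bound, with probability at least $1-n^{-10}$ the projection changes nothing in the two fixed-point equations or in the first $n$ ALS half-steps. After those half-steps, Lemma 4.3 gives $\|\Delta_t\|_F\le2^{-n}/100$, and the Frobenius norm keeps decreasing. The projection therefore never acts.

It remains to identify the starting point. Let $B$ be the right singular basis of $M_0$. The fixed-point equations show that $\mathrm{col}(B+\Delta_0)$ is an $r$-dimensional invariant subspace of $Y_0^\top Y_0$. Every unit vector $v$ in this subspace satisfies

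$$\|Y_0v\|\ge\frac{0.9}\kappa-C_1\nu\delta>C_1\nu\delta\ge\sigma_{r+1}(Y_0).$$

So it is the top right singular subspace of $Y_0$, which is $\mathrm{col}(W_0)$. The sequence $\Delta_t$ therefore describes Algorithm 1. Since $\|\Delta_0\|_F\le1/100$, Lemma 4.3 gives the stated rate. ∎
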